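\documentclass[10pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\inp}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\wk}{\text{weak$^\ast$}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\AD}{A(\mathbb{D})}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Inner Functions, Paley Operators and the Disk Algebra]
{Inner Functions, Paley Operators, \\ and Complemented Copies of the
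  Disk Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 46J10; Secondary 46B03, 46E15, 47B10}

\keywords{Uniform algebra, disk algebra, complemented subspace, inner
  function, absolutely summing operator}

\begin{abstract}
  We prove that every separable uniform algebra other than $C(X)$
  contains an almost isometric, almost contractively complemented copy
  of the disk algebra. Without separability, the dual of such an
  algebra contains an isometric, contractively complemented copy of
  $L^1/H^1_0$, and the algebra admits an absolutely summing surjection
  onto $\ell^2$. Nothing is assumed about Gleason parts. These results
  are infinite-dimensional counterparts of the local theorems of
  Kislyakov~\cite{K2} and Garling~\cite{Gar}.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem about uniform algebras asks how much of the linear
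structure of the disk algebra must be present in an arbitrary
\emph{proper} uniform algebra, that is, one different from $C(X)$. The
problem goes back to Glicksberg~\cite{Gl}, who asked whether a proper
uniform algebra can be complemented in $C(X)$. The simplest invariant
that separates the disk algebra from the spaces $C(X)$ is the map
$f\mapsto(\hat f(2^k))_{k\geq 0}$. It is an absolutely summing
surjection onto $\ell^2$, and any operator with these properties is
called a \emph{Paley operator}.

Kislyakov~\cite{K1} answered Glicksberg's question for algebras having
an ideal $\calJ$ and a character $\varphi$ with
$0<\norm{\varphi|_{\calJ}}<1$. This covers all algebras with a
nontrivial Gleason part, and it is under hypotheses of this kind that
the Paley operator has been carried over from the disk; see
Pe\l czy\'nski~\cite[Section 5]{P2} and Gamelin--Kislyakov~\cite{GK}.
There are, however, proper uniform algebras in which every character is
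a peak point~\cite{Co,CGI}. For arbitrary proper algebras,
Kislyakov~\cite{K2} later settled Glicksberg's question by showing that
they have no local unconditional structure, and Garling~\cite{Gar}
obtained related results on their duals.

These last theorems are local, and local information cannot produce a
Paley operator. Indeed, a $c_0$-sum of finite-dimensional spaces can
contain all finite-dimensional spaces uniformly complemented, and yet
every absolutely summing operator on it is compact. This leaves two
questions. Does every proper uniform algebra have a Paley operator? Is
the disk algebra itself complemented in every separable one? As far as
we know both have remained open. We show that the answer to both is
yes.

\subsection{Notation}
A uniform algebra on a compact Hausdorff space $X$ is a closed
subalgebra $\calA\subseteq C(X)$ that contains the constants and
separates points. Measures are regular complex Borel measures, and
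$f_*\mu$ is the image of $\mu$ under $f$. We write $\mu\perp\calJ$ if
$\int h\,d\mu=0$ for all $h\in\calJ$.

Normalized arc length on the circle $\bbT$ is denoted by $\sigma$. The
spaces $L^p$ and $H^p$ refer to $\sigma$, $H^1_0=zH^1$, and $\AD$ is the
disk algebra. For $0<s<1$ the Poisson operator $P_s$ multiplies the
$k$th Fourier coefficient by $s^{\abs{k}}$. The norm of a function is
the supremum norm unless a subscript says otherwise.

\subsection{Statement of main results}
Our first theorem concerns separable algebras.

\begin{thm}\label{main}
  Let $\calA$ be a separable proper uniform algebra and let $\eps>0$.
  Then there are linear operators $U:\AD\to\calA$ and $V:\calA\to\AD$
  such that $VU$ is the identity of $\AD$ and
  $\norm{U}\norm{V}\leq 1+\eps$.
\end{thm}

Thus $UV$ projects $\calA$ onto a subspace isomorphic to $\AD$. It
follows that the disk algebra is, as a Banach space, the unique
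smallest separable proper uniform algebra.

\begin{cor}\label{maincor}
  Let $\calA$ be a separable proper uniform algebra.
  \begin{enumerate}
  \item The Banach spaces $\calA$ and $\calA\oplus\AD$ are isomorphic.
  \item If $\calA$ is isomorphic to a complemented subspace of $\AD$,
    then $\calA$ is isomorphic to $\AD$.
  \end{enumerate}
\end{cor}

The algebra $H^\infty$ shows that separability cannot be dropped from
Theorem~\ref{main}. On passing to the dual we can remove both this
assumption and the $\eps$. This is our second main result.

\begin{thm}\label{dual}
  Let $\calA$ be any proper uniform algebra.
  \begin{enumerate}
  \item There are contractions $S:L^1/H^1_0\to\calA^*$ and
    $Q:\calA^*\to L^1/H^1_0$ such that $QS$ is the identity. Hence
    $H^\infty$ is isometric to the range of a \wk-continuous contractive
    projection on $\calA^{**}$.
  \item There is an absolutely summing operator from $\calA$ onto
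    $\ell^2$.
  \end{enumerate}
\end{thm}

The paper is arranged as follows. In Section~\ref{extremal} we solve an
extremal problem by duality and pass to a cyclic subspace, which yields
an inner function in $\calA^{**}$. In Section~\ref{sweep} we exchange
it for an element of $\calA$, at the cost of an error that is small in
$L^1$. In Section~\ref{complement} we construct an inner function on the
disk whose averaging operator makes these errors uniformly small and
makes countably many given functions continuous. This proves
Theorem~\ref{main}. Section~\ref{paley}, which depends only on
Section~\ref{extremal}, contains the proof of Theorem~\ref{dual} and an
application.

Several ingredients are classical. Dividing an annihilating measure by
$z-a$ is a device of Bishop~\cite{Bi}, and comparing the quotients at
two points is the idea behind Browder's metric density
theorem~\cite{Br}. The extremal problem is modeled on the one for a
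character and an ideal, as in~\cite{K1} and~\cite[Section 5]{P2}; the
point here is that no character is needed. The averaging operators in
Section~\ref{complement} are Aleksandrov operators, for which
see~\cite{CMR}. Theorem~\ref{main} should also be compared with
Pe\l czy\'nski's theorem~\cite{P1} that a uniform algebra on an
uncountable compact metric space contains a complemented copy of
$C[0,1]$.

\section{The extremal problem}\label{extremal}
In this section and the next, $\calA$ is a proper uniform algebra on
$X$, not necessarily separable.

\subsection{The bidual of a uniform algebra}
The bidual $C(X)^{**}$ is a commutative von Neumann algebra. We identify
$\calA^{**}$ with the \wk-closure of $\calA$ in it, which is a
subalgebra. For a positive measure $\mu$ on $X$, the adjoint of the
inclusion $L^1(\mu)\to C(X)^*$ is a \wk-continuous $*$-homomorphism from
$C(X)^{**}$ to $L^\infty(\mu)$. We use it to regard
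$F\in C(X)^{**}$ as a function defined $\mu$-almost everywhere, so that
$\inp{F}{\psi\mu}=\int F\psi\,d\mu$ for $\psi\in L^1(\mu)$.

Let $H^2(\mu)$ be the closure of $\calA$ in $L^2(\mu)$. This subspace is
weakly closed and invariant under multiplication by $\calA$. It is
therefore invariant under multiplication by $\calA^{**}$.

\subsection{Two nearby ideals}
The following lemma takes the place of two points in one Gleason part.

\begin{lemma}\label{twoideals}
  There are $f\in\calA$, distinct $a,b\in\bbC$, and measures
  $\nu_a,\nu_b$ on $X$ such that
  \[
  \nu_a\perp(f-a)\calA,\qquad \nu_b\perp(f-b)\calA,\qquad
  \norm{\nu_a-\nu_b}<\abs{\nu_a(X)}.
  \]
\end{lemma}
\begin{proof}
  By the Stone--Weierstrass theorem there is $f\in\calA$ with
  $\bar f\notin\calA$. Choose $\eta\perp\calA$ with
  $\int\bar f\,d\eta\neq0$. Then $f_*\eta$ is a nonzero compactly
  supported measure in the plane. By Fubini's theorem
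  $\int\abs{f-a}^{-1}d\abs{\eta}$ is finite for almost every
  $a\in\bbC$ with respect to area. Moreover, a compactly supported
  measure whose Cauchy transform vanishes almost everywhere is
  zero~\cite[Section II.8]{Ga}. Hence, for some $\delta>0$, there is an
  uncountable set $\Omega$ of points $a$ at which
  \[
  \int\frac{d\abs{\eta}}{\abs{f-a}}<\infty
  \qquad\text{and}\qquad
  \abs{\int\frac{d\eta}{f-a}}>\delta .
  \]
  For $a\in\Omega$ put $\nu_a=(f-a)^{-1}\eta$. Since $(f-a)\nu_a=\eta$,
  we have $\nu_a\perp(f-a)\calA$. The functions $(z-a)^{-1}$,
  $a\in\Omega$, lie in the separable space $L^1(f_*\abs{\eta})$, so two
  of them, with distinct indices $a$ and $b$, are at distance less than
  $\delta$. That distance equals $\norm{\nu_a-\nu_b}$.
\end{proof}

\subsection{The existence of an inner function}

\begin{thm}\label{inner}
  There are $G\in\calA^{**}$ with $\norm{G}=1$ and a probability measure
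  $m$ on $X$ such that $\abs{G}=1$ $m$-almost everywhere and
  \begin{equation}\label{annihilate}
    \int Gh\,dm=0\qquad\text{for all }h\in\calA^{**}.
  \end{equation}
\end{thm}
\begin{proof}
  Keep the notation of Lemma~\ref{twoideals}. Let $\calJ=(f-b)\calA$,
  and let $c$ be the norm of $\nu_a$ as a functional on $\calJ$. We have
  \begin{equation}\label{value}
    \int(f-b)\,d\nu_a=(a-b)\nu_a(X)\neq0 ,
  \end{equation}
  and $\nu_b\perp\calJ$. Therefore
  \begin{equation}\label{gap}
    0<c\leq\norm{\nu_a-\nu_b}<\abs{\nu_a(X)}.
  \end{equation}
  By the Hahn--Banach theorem there is a measure $\lambda$ with
  $\norm{\lambda}=c$ and $\lambda-\nu_a\perp\calJ$. Choose $g_n$ in the
  unit ball of $\calJ$ with $\int g_n\,d\lambda\to c$, and let
  $G\in\calA^{**}$ be a \wk-cluster point of this sequence. Then
  $\norm{G}\leq1$ and $\int G\,d\lambda=\norm{\lambda}$. Writing
  $\mu=\abs{\lambda}$, we conclude that $\abs{G}=1$ $\mu$-almost
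  everywhere and $\mu=G\lambda$.

  If $h\in\calA$, then $g_n(f-a)h$ belongs to both $\calJ$ and
  $(f-a)\calA$, so
  \[
  \int g_n(f-a)h\,d\lambda=\int g_n(f-a)h\,d\nu_a=0 .
  \]
  Passing to the cluster point, and then to the closure of $\calA$ in
  $L^2(\mu)$, we obtain
  \begin{equation}\label{muperp}
    \int(f-a)h\,d\mu=0\qquad\text{for all }h\in\calH:=H^2(\mu).
  \end{equation}

  We claim that $\bar G\notin\calH$. Otherwise we could take $h=\bar G$
  in~\eqref{muperp} and get $\int(f-a)\,d\lambda=0$. By~\eqref{value},
  this would give
  \[
  (a-b)\lambda(X)=\int(f-b)\,d\lambda=\int(f-b)\,d\nu_a=(a-b)\nu_a(X).
  \]
  Hence $\abs{\nu_a(X)}\leq\norm{\lambda}=c$, contrary to~\eqref{gap}.

  Multiplication by $G$ is an isometry on $\calH$, and the claim says
  that its range does not contain $1$. Choose a unit vector
  $k\in\calH\ominus G\calH$ and put $m=\abs{k}^2\mu$. For
  $h\in\calA^{**}$ we have $hk\in\calH$, and so
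  $\int Gh\,dm=\inp{Ghk}{k}_{L^2(\mu)}=0$.
\end{proof}

\section{A Sweeping Operator}\label{sweep}
To map $\AD$ into $\calA$ we need an element of $\calA$ in place of $G$.
It is not enough to approximate $G$ in $L^2(m)$, since all powers must
be controlled at once. We therefore perturb the measure as well.

\begin{prop}\label{sweeping}
  Let $0<\eps<1$. There are $g\in\calA$ with $\norm{g}=1$, a linear map
  $L:\calA\to H^1$, and nonnegative functions $w,e\in L^1$ such that
  \[
  1-\eps\leq\int w\,d\sigma\leq1,\qquad \int e\,d\sigma\leq\eps ,
  \]
  and such that, for $h\in\calA$ and $p\in\AD$, almost everywhere on
  $\bbT$,
  \begin{equation}\label{order}
    \abs{Lh}\leq\norm{h}(w+e),\qquad
    \abs{L(p\circ g)-wp}\leq\norm{p}e .
  \end{equation}
\end{prop}
\begin{proof}
  Let $G$ and $m$ be as in Theorem~\ref{inner}, and choose $\delta>0$
  with $\delta+2\sqrt{2\delta}\leq\eps$. The functional
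  $\ell(h)=\int h\bar G\,dm$ has norm one on $\calA$, because
  $\inp{G}{\ell}=1$. The Bishop--Phelps theorem~\cite{BP} says that the
  norm-attaining functionals are dense in $\calA^*$. So there are
  $\ell'\in\calA^*$ and $g\in\calA$ with
  \[
  \norm{\ell-\ell'}\leq\delta,\qquad \norm{\ell'}=\norm{g}=\ell'(g)=1 .
  \]
  Represent $\ell'$ by a measure $\lambda'$ of norm one. Then
  $m'=g\lambda'$ is a probability measure, and $\abs{g}=1$ $m'$-almost
  everywhere. Also,
  \[
  \int\abs{g-G}^2dm\leq2-2\operatorname{Re}\ell(g)\leq2\delta .
  \]
  For $h\in\calA$, it follows from~\eqref{annihilate} that
  \[
  \abs{\int gh\,dm'}=\abs{\ell'(g^2h)}
  \leq\delta\norm{h}+\abs{\int(g^2-G^2)\bar Gh\,dm}\leq\eps\norm{h}.
  \]
  Hence there is a measure $\kappa$ with $\norm{\kappa}\leq\eps$ such
  that $\eta=gm'-\kappa$ annihilates $\calA$.

  For a measure $\nu$ on $X$ let $B\nu$ be the sweep of $g_*\nu$ to the
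  circle. That is,
  \[
  \int\psi\,dB\nu=\int\tilde\psi\circ g\,d\nu\qquad(\psi\in C(\bbT)),
  \]
  where $\tilde\psi$ is the harmonic extension of $\psi$ to the closed
  disk. The map $B$ is linear and positive, preserves total mass, and
  satisfies $\abs{B\nu}\leq B\abs{\nu}$. Let $w$ and $e$ be the
  densities of the absolutely continuous parts of $Bm'$ and
  $B\abs{\kappa}$. Then $\int w\,d\sigma\leq1$ and
  $\int e\,d\sigma\leq\eps$.

  If $h\in\calA$ and $n\geq0$, then
  $\int z^n\,dB(h\eta)=\int g^nh\,d\eta=0$. By the F.~and M.~Riesz
  theorem there is a unique $Lh\in H^1$ with $B(h\eta)=z(Lh)\sigma$.
  Since $\abs{B(h\eta)}\leq\norm{h}(Bm'+B\abs{\kappa})$, we get the first
  inequality in~\eqref{order}. Because $\abs{g}=1$ $m'$-almost
  everywhere, we also have
  \[
  z\,L(p\circ g)\,\sigma=zp\,Bm'-B\big((p\circ g)\kappa\big).
  \]
  Comparing absolutely continuous parts gives the second inequality.
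  Comparing singular parts for $p=1$ shows that the singular part of
  $Bm'$ has mass at most $\eps$. Thus $\int w\,d\sigma\geq1-\eps$.
\end{proof}

\section{A complementation theorem for separable uniform algebras}
\label{complement}

\subsection{Averaging over an inner function}
Let $\theta$ be an inner function on $\bbD$ with $\theta(0)=0$. Then
$\theta_*\sigma=\sigma$, and for $f\in L^1$ we let $E_\theta f$ be the
density of $\theta_*(f\sigma)$. In other words,
\[
\int(E_\theta f)\psi\,d\sigma=\int f\,(\psi\circ\theta)\,d\sigma
\qquad(\psi\in L^\infty).
\]
The operator $E_\theta$ is a positive contraction on $L^1$. Taking
$\psi=z^k$ with $k\geq1$ shows that it maps $H^1$ into $H^1$. If $I$ is
another inner function vanishing at $0$, and $\psi\in L^\infty$, then
\begin{equation}\label{module}
  E_{\theta\circ I}=E_\theta E_I,\qquad
  E_\theta\big((\psi\circ\theta)f\big)=\psi E_\theta f .
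\end{equation}

For $0<r<1$ and a positive integer $N$, set
\[
b_r(z)=\frac{r+z}{1+rz},\qquad \theta_{r,N}(z)=z\,b_r(z^N).
\]
When $r$ is near $1$, the Blaschke product $\theta_{r,N}$ is close to
$z$ on most of the circle. When $N$ is large, its averaging operator
imitates $P_r$. The next two lemmas make this precise.

\begin{lemma}\label{onestep}
  Let $f\in L^1$, $\chi\in C(\bbT)$ and $0<r,s<1$, and put
  $\tau=(b_r)_*(\chi\sigma)$. As $N\to\infty$,
  \[
  P_sE_{\theta_{r,N}}\big(\chi(z^N)f\big)\longrightarrow\tau*P_sf
  \qquad\text{uniformly on }\bbT .
  \]
  If $\chi=1$, the limit is $P_{sr}f$.
\end{lemma}
\begin{proof}
  The $k$th Fourier coefficient of $E_{\theta_{r,N}}(\chi(z^N)f)$ is
  \[
  \int f(z)z^{-k}\,(\chi b_r^{-k})(z^N)\,d\sigma(z).
  \]
  Approximate $\chi b_r^{-k}$ uniformly by trigonometric polynomials and
  apply the Riemann--Lebesgue lemma. We find that this coefficient tends
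  to $\hat f(k)\int\chi b_r^{-k}d\sigma=\hat f(k)\hat\tau(k)$. All the
  coefficients are bounded by $\norm{\chi}\norm{f}_1$, and
  $\sum s^{\abs{k}}<\infty$, so uniform convergence follows. If
  $\chi=1$, then $\hat\tau(k)=r^{\abs{k}}$.
\end{proof}

\begin{lemma}\label{cutoff}
  For each $\delta>0$ there is $\varphi\in\AD$ such that
  \[
  \abs{\varphi}\leq1,\qquad
  \abs{1-\varphi}\leq1-\abs{\varphi}+\delta,\qquad
  \int\abs{1-\varphi}\,d\sigma\leq\delta,
  \]
  and $\norm{\varphi\,(b_r-1)}\leq\delta$ for all $r$ sufficiently close
  to $1$.
\end{lemma}
\begin{proof}
  Take $\varphi(z)=((1+z)/2)^t$ with $t>0$. Then $\abs{\varphi}\leq1$
  and $\abs{\arg\varphi}\leq t\pi/2$, so that
  $\abs{1-\varphi}\leq1-\abs{\varphi}+t\pi/2$. As $t\to0$ we have
  $\varphi\to1$ except at $-1$. Hence the first three conditions hold
  for small $t$. Fix such a $t$. The last condition holds because
  $\varphi(-1)=0$, while $b_r\to1$ uniformly outside each neighborhood
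  of $-1$ as $r\to1$.
\end{proof}

\subsection{The existence of a smoothing inner function}
We now compose infinitely many of the maps $\theta_{r,N}$. The limit $I$
need not be continuous, so composition with $I$ is replaced by an
operator $W$ that preserves $\AD$.

\begin{prop}\label{smoothing}
  Let $0<\eps<1$, and let $w,e,f_1,f_2,\ldots$ belong to $L^1$, with
  $w\geq0$ and $\int w\,d\sigma\leq1$. There are an inner function $I$
  with $I(0)=0$ and a linear operator $W:\AD\to\AD$ with
  $\norm{W}\leq1+\eps$ such that
  \begin{enumerate}
  \item $E_If_j$ is continuous for every $j$;
  \item $\norm{E_If-\int f\,d\sigma}\leq\eps$ for $f=w$ and for $f=e$;
  \item $\norm{E_I(w\,Wp)-p\,E_Iw}\leq4\eps\norm{p}$ for every
    $p\in\AD$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Put $\delta_n=2^{-n-1}\eps$ for $n\geq0$. For $n\geq1$ let $\varphi_n$
  be given by Lemma~\ref{cutoff} with $\delta=\delta_n$. Choose
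  $0<r_1<r_2<\cdots<1$ so that
  \begin{equation}\label{rn}
    1-r_n\leq4^{-n},\qquad \norm{\varphi_n(b_{r_n}-1)}\leq\delta_n .
  \end{equation}
  Let $\rho_n=\prod_{k>n}r_k$. Then $0<\rho_n\leq r_{n+1}$,
  $\rho_nr_n=\rho_{n-1}$ and $\rho_n\to1$. These numbers are now fixed.

  Given positive integers $N_0,N_1,\ldots$, we define $I_0=z^{N_0}$ and,
  for $n\geq1$,
  \[
  I_n=\theta_{r_n,N_n}\circ I_{n-1},\qquad
  \Phi_n=\varphi_n\big(I_{n-1}^{N_n}\big),\qquad
  d_n=w\abs{1-\Phi_n}.
  \]
  Each $I_n$ is a finite Blaschke product vanishing at $0$, and
  $\Phi_n\in\AD$. Write $E_n=E_{I_n}$ and
  \[
  \calF_n=\{w,e,f_1,\ldots,f_n,d_1,\ldots,d_{n-1}\}.
  \]
  Note that $\calF_n$ depends only on $N_0,\ldots,N_{n-1}$.

  \emph{The choice of the integers.} We will arrange that
  \begin{equation}\label{c0}
    \Big\|P_sE_0f-\int f\,d\sigma\Big\|\leq\delta_0
    \qquad(f\in\{w,e\},\ 0<s\leq r_2),
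  \end{equation}
  and that for $n\geq1$
  \begin{align}
    \label{c1}
    \norm{P_sE_nf-P_{sr_n}E_{n-1}f}&\leq\delta_n
    \qquad(f\in\calF_n,\ 0<s\leq r_{n+2}),\\
    \label{c2}
    \norm{P_{\rho_n}E_nd_n}&\leq3\delta_n .
  \end{align}
  The Poisson operators form a semigroup of contractions on $L^\infty$,
  so in~\eqref{c0} and~\eqref{c1} it suffices to treat the largest value
  of $s$. The $k$th Fourier coefficient of $E_0f$ is $\hat f(kN_0)$.
  Hence~\eqref{c0} holds for large $N_0$.

  Suppose that $N_0,\ldots,N_{n-1}$ have been chosen. Applying
  Lemma~\ref{onestep} with $\chi=1$ to the functions $E_{n-1}f$,
  $f\in\calF_n$, we see that~\eqref{c1} holds for all large $N_n$. Since
  $sr_j\leq r_{j+1}$, the estimates already obtained can be chained
  together, and they give
  \begin{equation}\label{chain}
    \Big\|P_sE_{n-1}f-\int f\,d\sigma\Big\|
    \leq\delta_0+\cdots+\delta_{n-1}\leq\eps
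    \qquad(f\in\{w,e\},\ 0<s\leq r_{n+1}).
  \end{equation}
  In particular $\norm{P_{\rho_n}E_{n-1}w}\leq2$. Let
  $\chi=\abs{1-\varphi_n}$. By~\eqref{module},
  \[
  E_nd_n=E_{\theta_{r_n,N_n}}\big(\chi(z^{N_n})E_{n-1}w\big).
  \]
  By Lemma~\ref{onestep}, as $N_n\to\infty$ the function
  $P_{\rho_n}E_nd_n$ tends uniformly to $\tau*P_{\rho_n}E_{n-1}w$, where
  $\norm{\tau}=\int\chi\,d\sigma\leq\delta_n$. The limit has norm at
  most $2\delta_n$, so~\eqref{c2} also holds for all large $N_n$. This
  completes the induction.

  \emph{The function $I$.} On $\bbT$ we have
  \begin{equation}\label{increment}
    \abs{I_n-I_{n-1}}=\big|b_{r_n}\big(I_{n-1}^{N_n}\big)-1\big| .
  \end{equation}
  Hence $\norm{I_n-I_{n-1}}_2^2=\norm{b_{r_n}-1}_2^2=2(1-r_n)$.
  By~\eqref{rn}, the sequence $I_n$ converges in $L^2$ and almost
  everywhere to an inner function $I$ with $I(0)=0$.

  Suppose that $f\in\calF_n$ for all $n>j$. Taking $s=\rho_n$
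  in~\eqref{c1} gives
  \[
  \norm{P_{\rho_n}E_nf-P_{\rho_{n-1}}E_{n-1}f}\leq\delta_n\qquad(n>j).
  \]
  So the continuous functions $P_{\rho_n}E_nf$ converge uniformly. Their
  $k$th Fourier coefficients are
  $\rho_n^{\abs{k}}\int fI_n^{-k}d\sigma$, and these tend to
  $\int fI^{-k}d\sigma$ by dominated convergence. The limit is therefore
  $E_If$. Thus $E_If$ is continuous, and
  \begin{equation}\label{tail}
    \norm{E_If-P_{\rho_j}E_jf}\leq\sum_{n>j}\delta_n=\delta_j .
  \end{equation}
  This proves (1). Assertion (2) follows from~\eqref{c0}
  and~\eqref{tail} with $j=0$. Taking $f=d_j$ in~\eqref{tail} and
  using~\eqref{c2}, we also get
  \begin{equation}\label{errors}
    \sum_{j\geq1}\norm{E_Id_j}\leq\sum_{j\geq1}4\delta_j=2\eps .
  \end{equation}

  \emph{The operator $W$.} Let $\Pi_0=1$ and $\Pi_n=\Phi_1\cdots\Phi_n$.
  Define $W_n:\AD\to\AD$ by
  \begin{align}
    \label{w1}
    W_np&=p\circ I_0+\sum_{k=1}^n\Pi_k\,(p\circ I_k-p\circ I_{k-1})\\
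    \label{w2}
    &=\sum_{k=1}^n\Pi_{k-1}(1-\Phi_k)\,(p\circ I_{k-1})
    +\Pi_n\,(p\circ I_n).
  \end{align}
  By Lemma~\ref{cutoff},
  $\abs{\Pi_{k-1}(1-\Phi_k)}\leq\abs{\Pi_{k-1}}-\abs{\Pi_k}+\delta_k$.
  Hence~\eqref{w2} gives $\norm{W_n}\leq1+\eps$. If $p$ is a polynomial,
  then by~\eqref{increment} and~\eqref{rn} the $k$th term of the sum
  in~\eqref{w1} has norm at most
  \[
  \norm{p'}\,\norm{\Phi_k(I_k-I_{k-1})}\leq\norm{p'}\delta_k .
  \]
  It follows that $W_n$ converges strongly to an operator $W$ on $\AD$
  with $\norm{W}\leq1+\eps$.

  The coefficients in~\eqref{w2} add up to $1$, so
  $\abs{W_np-p\circ I_n}\leq2\norm{p}\sum_{k\leq n}\abs{1-\Phi_k}$.
  Letting $n\to\infty$ and multiplying by $w$, we obtain
  \[
  \abs{w\,Wp-w\,(p\circ I)}\leq2\norm{p}\sum_{k\geq1}d_k
  \]
  almost everywhere. The series converges in $L^1$, because
  $\int d_k\,d\sigma=\int E_Id_k\,d\sigma$. Apply the positive operator
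  $E_I$ and use~\eqref{module} and~\eqref{errors}. This gives (3).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
It remains to combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{main}]
  Let $0<\eps<1/10$, and let $g,L,w,e$ be given by
  Proposition~\ref{sweeping}. Choose a dense sequence $(h_j)$ in
  $\calA$, and apply Proposition~\ref{smoothing} to $w$, $e$ and
  $f_j=Lh_j$. Define
  \[
  Up=(Wp)\circ g\quad(p\in\AD),\qquad V_0h=E_ILh\quad(h\in\calA).
  \]
  Then $U$ maps $\AD$ into $\calA$, and $\norm{U}\leq1+\eps$.

  By Proposition~\ref{smoothing}(2) we have
  $1-2\eps\leq E_Iw\leq1+\eps$ and $0\leq E_Ie\leq2\eps$.
  So~\eqref{order} gives
  \[
  \abs{V_0h}\leq\norm{h}\,E_I(w+e)\leq(1+3\eps)\norm{h}.
  \]
  As $V_0h\in H^1$, the operator $V_0$ maps $\calA$ boundedly into
  $H^\infty$. Each $V_0h_j$ is continuous on $\bbT$, and $\AD$ is closed
  in $H^\infty$. Hence $V_0$ maps all of $\calA$ into $\AD$.

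  For $p\in\AD$ write
  \[
  V_0Up-p=E_I\big(L((Wp)\circ g)-w\,Wp\big)
  +\big(E_I(w\,Wp)-p\,E_Iw\big)+p\,(E_Iw-1).
  \]
  By~\eqref{order} the first term has norm at most
  $2\eps(1+\eps)\norm{p}$. The second has norm at most $4\eps\norm{p}$,
  and the third at most $2\eps\norm{p}$. Thus $V_0U$ is within $10\eps$
  of the identity of $\AD$, and so is invertible. If
  $V=(V_0U)^{-1}V_0$, then $VU$ is the identity and
  \[
  \norm{U}\norm{V}\leq\frac{(1+\eps)(1+3\eps)}{1-10\eps}.
  \]
  The right-hand side tends to $1$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
  Wojtaszczyk~\cite{W} proved that $\AD$ is isomorphic to the $c_0$-sum
  of countably many copies of itself. In particular
  $\AD\cong\AD\oplus\AD$. By Theorem~\ref{main} we have
  $\calA\cong Y\oplus\AD$ for some space $Y$, and (1) follows. If also
  $\AD\cong\calA\oplus Z$, then
  \[
  \AD\cong c_0(\calA)\oplus c_0(Z)
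  \cong\calA\oplus c_0(\calA)\oplus c_0(Z)
  \cong\calA\oplus\AD\cong\calA .
  \qedhere
  \]
\end{proof}

\subsection{Examples}
Three examples indicate the scope of Theorem~\ref{main}.

\begin{enumerate}
\item Let $K\subseteq\bbC$ be compact, and let $R(K)$ be the uniform
  closure of the rational functions with poles off $K$. Either
  $R(K)=C(K)$, or $R(K)$ contains a complemented copy of $\AD$. This
  applies to Swiss cheeses, which have no interior.

\item Cole~\cite{Co} constructed a separable proper uniform algebra in
  which every character is a peak point, and a doubly generated example
  is given in~\cite{CGI}. Their Gleason parts are trivial, so every
  unital homomorphism from such an algebra into $\AD$ takes values in
  the constants. They nevertheless contain $\AD$ as a complemented
  subspace. In particular, $V$ cannot in general be multiplicative.

\item The disk algebra is separable and contains $c_0$, so it contains a
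  complemented copy of $c_0$ by Sobczyk's theorem. No dual space has a
  complemented subspace isomorphic to $c_0$. Hence the conclusion of
  Theorem~\ref{main} fails for the nonseparable algebra $H^\infty$.
\end{enumerate}

\section{Applications of Theorem~\ref{inner}: Paley Operators}
\label{paley}
We return to an arbitrary proper uniform algebra $\calA$. Two classical
results about the disk are needed; see~\cite[Sections 1 and 3]{P2}
and~\cite{F}. The first is the decomposition
\begin{equation}\label{riesz}
  \AD^*=L^1/H^1_0\oplus_1M_s ,
\end{equation}
where $M_s$ is the space of singular measures on $\bbT$. The second is
the following.

\begin{thm}[Paley]\label{paleythm}
  There is a constant $C$ such that
  $\big(\sum_{k\geq0}|\hat f(2^k)|^2\big)^{1/2}\leq C\norm{f}_1$ for all
  $f\in H^1$, and such that for each $c\in\ell^2$ there is $f\in\AD$
  with $\norm{f}\leq C\norm{c}_2$ and $\hat f(2^k)=c_k$ for all $k$.
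\end{thm}

\begin{proof}[Proof of Theorem~\ref{dual}]
  Let $G$ and $m$ be as in Theorem~\ref{inner}. Then $\int G^n\,dm=0$
  for $n\geq1$, so $G_*m=\sigma$. For $\psi\in L^1$ the functional
  \[
  h\mapsto\int h\,(\psi\circ G)\,dm
  \]
  on $\calA$ has norm at most $\norm{\psi}_1$. By~\eqref{annihilate} it
  is zero when $\psi=z^n$ with $n\geq1$, and hence when
  $\psi\in H^1_0$. This defines a contraction $S:L^1/H^1_0\to\calA^*$.

  If $p\in\AD$, then $p(G)\in\calA^{**}$ and $\norm{p(G)}\leq\norm{p}$.
  For $\ell\in\calA^*$ let $Q\ell$ be the first component,
  in~\eqref{riesz}, of the functional $p\mapsto\inp{p(G)}{\ell}$. Then
  $Q$ is a contraction. Since
  \[
  \inp{p(G)}{S[\psi]}=\int(p\psi)\circ G\,dm=\int p\psi\,d\sigma ,
  \]
  the operator $QS$ is the identity. It follows that $S$ and $Q^*$ are
  isometries and that $Q^*S^*$ is a projection of $\calA^{**}$ onto
  $Q^*H^\infty$. This proves (1).

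  For (2), define
  \[
  Th=\Big(\int h\,\bar G^{2^k}dm\Big)_{k\geq0}\qquad(h\in\calA).
  \]
  Let $Rh$ be the density of $G_*(hm)$ with respect to $\sigma$.
  By~\eqref{annihilate} it lies in $H^1$, and the entries of $Th$ are
  its Fourier coefficients at the points $2^k$. Theorem~\ref{paleythm}
  gives
  \[
  \norm{Th}_2\leq C\norm{Rh}_1\leq C\int\abs{h}\,dm ,
  \]
  so $T:\calA\to\ell^2$ is absolutely summing. If $c\in\ell^2$ and
  $\psi_c=\sum_kc_k\bar z^{2^k}$, then $T^*c=S[\psi_c]$. Choose
  $f\in\AD$ with $\hat f(2^k)=\bar c_k$ and $\norm{f}\leq C\norm{c}_2$.
  Then $\int f\psi_c\,d\sigma=\norm{c}_2^2$, and therefore
  \[
  \norm{T^*c}=\norm{[\psi_c]}_{L^1/H^1_0}\geq C^{-1}\norm{c}_2 .
  \]
  Since $T^*$ is bounded below, $T$ is onto.
\end{proof}

We finish with three characterizations of $C(X)$. Recall that a complex
Banach space has the analytic Radon--Nikod\'ym property if every bounded
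analytic function from $\bbD$ into it has radial limits in norm almost
everywhere.

\begin{cor}
  For a uniform algebra $\calA$ on $X$ the following are equivalent.
  \begin{enumerate}
  \item $\calA=C(X)$.
  \item Every absolutely summing operator from $\calA$ to $\ell^2$ is
    compact.
  \item $\calA$ has no Paley operator.
  \item $\calA^*$ has the analytic Radon--Nikod\'ym property.
  \end{enumerate}
\end{cor}
\begin{proof}
  Absolutely summing operators from $C(X)$ to a reflexive space are
  nuclear~\cite[Chapter VI]{DU}, so (1) implies (2). Clearly (2) implies
  (3), and (3) implies (1) by Theorem~\ref{dual}(2).

  Every $L^1$-space has the analytic Radon--Nikod\'ym
  property~\cite{BD}, so (1) implies (4). On the other hand, the
  function $\zeta\mapsto\sum_{n\geq0}\zeta^n[\bar z^n]$ is analytic from
  $\bbD$ to $L^1/H^1_0$. Its value at $\zeta$ is the functional of
  evaluation at $\zeta$, so it is bounded. Its Taylor coefficients all
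  have norm one, so by the Riemann--Lebesgue lemma it cannot have radial
  limits almost everywhere. Hence (4) implies (1) by
  Theorem~\ref{dual}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} E.~Bishop, \emph{A minimal boundary for function algebras},
  Pacific J. Math. \textbf{9} (1959), 629--642.

\bibitem{BP} E.~Bishop and R.~R. Phelps, \emph{A proof that every Banach
    space is subreflexive}, Bull. Amer. Math. Soc. \textbf{67} (1961),
  97--98.

\bibitem{Br} A.~Browder, \emph{Point derivations on function algebras},
  J. Funct. Anal. \textbf{1} (1967), 22--27.

\bibitem{BD} A.~V. Bukhvalov and A.~A. Danilevich, \emph{Boundary
    properties of analytic and harmonic functions with values in Banach
    space}, Math. Notes \textbf{31} (1982), 104--110.

\bibitem{CMR} J.~A. Cima, A.~L. Matheson and W.~T. Ross, \emph{The Cauchy
    transform}, Math. Surveys Monogr., vol.~125, Amer. Math. Soc., 2006.

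\bibitem{Co} B.~J. Cole, \emph{One-point parts and the peak point
    conjecture}, Ph.D. thesis, Yale University, 1968.

\bibitem{CGI} B.~J. Cole, S.~N. Ghosh and A.~J. Izzo, \emph{A hull with
    no nontrivial Gleason parts}, Indiana Univ. Math. J. \textbf{67}
  (2018), 739--752.

\bibitem{DU} J.~Diestel and J.~J. Uhl, Jr., \emph{Vector measures}, Math.
  Surveys, vol.~15, Amer. Math. Soc., 1977.

\bibitem{F} J.~J.~F. Fournier, \emph{An interpolation problem for
    coefficients of $H^\infty$ functions}, Proc. Amer. Math. Soc.
  \textbf{42} (1974), 402--408.

\bibitem{Ga} T.~W. Gamelin, \emph{Uniform algebras}, Prentice-Hall, 1969.

\bibitem{GK} T.~W. Gamelin and S.~V. Kislyakov, \emph{Uniform algebras as
    Banach spaces}, Handbook of the geometry of Banach spaces, vol.~I,
  North-Holland, 2001, 671--706.

\bibitem{Gar} D.~J.~H. Garling, \emph{On the dual of a proper uniform
    algebra}, Bull. London Math. Soc. \textbf{21} (1989), 279--284.

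\bibitem{Gl} I.~Glicksberg, \emph{Some uncomplemented function algebras},
  Trans. Amer. Math. Soc. \textbf{111} (1964), 121--137.

\bibitem{K1} S.~V. Kislyakov, \emph{Uncomplemented uniform algebras},
  Mat. Zametki \textbf{18} (1975), 91--96.

\bibitem{K2} S.~V. Kislyakov, \emph{Proper uniform algebras are
    uncomplemented}, Dokl. Akad. Nauk SSSR \textbf{309} (1989), 795--798.

\bibitem{P1} A.~Pe\l czy\'nski, \emph{Some linear topological properties
    of separable function algebras}, Proc. Amer. Math. Soc. \textbf{18}
  (1967), 652--660.

\bibitem{P2} A.~Pe\l czy\'nski, \emph{Banach spaces of analytic functions
    and absolutely summing operators}, CBMS Regional Conf. Ser. in Math.,
  vol.~30, Amer. Math. Soc., 1977.

\bibitem{W} P.~Wojtaszczyk, \emph{On projections in spaces of bounded
    analytic functions with applications}, Studia Math. \textbf{65}
  (1979), 147--173.

\end{thebibliography}

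\end{document}
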